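\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Poincar\'e series in variable curvature]{Poincar\'e series and Selberg's Riemann hypothesis in variable curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

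\begin{document}

\begin{abstract}
We show that the Poincar\'e series of a surface, viewed as an operator, is the inverse of an explicit family which is self-adjoint on the real axis. We deduce that Selberg's theorem is stable under $C^0$ pinching of the curvature, uniformly in the genus and in the frequency. If the curvature is $\eps$-close to $-1$, then away from the imaginary axis every zero of the Ruelle zeta function is real or lies within $O(\eps)$ of the line $\Re s=1/2$, and the exceptional real zeros correspond to the small eigenvalues of the Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a closed connected oriented surface with curvature $\kappa<0$. For $x,y\in\Sigma$ and large $\Re s$, set
$$
\eta_{x,y}(s)=\sum_{\gamma:x\rightsquigarrow y}e^{-s\ell(\gamma)},\qquad \zeta(s)=\prod_{\gamma}\bigl(1-e^{-s\ell(\gamma)}\bigr).
$$
The sum is over the geodesic arcs from $x$ to $y$, and the product is over the primitive oriented closed geodesics. Both functions continue meromorphically to $\mathbb C$, see \cite{DR} and \cite{GLP,DZ16}. We write $\eta(s)$ for the operator on $L^2(\Sigma)$ with kernel $\eta_{x,y}(s)$, and $0=\lambda_0<\lambda_1\le\cdots$ for the eigenvalues of $-\Delta$.

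When $\kappa=-1$, the zeros of $\zeta$ in $\{\Re s>0\}$ are the solutions of $s(1-s)=\lambda_j$, by Selberg's theorem \cite{Se}. They are therefore real or on the line $\Re s=1/2$. Our main result extends this to variable curvature.

\begin{theo}\label{thm:main}
Let $0<\sigma_0<1/2$. There are constants $C,C'$, depending only on $\sigma_0$, such that the following holds whenever $-1\le\kappa\le-1+\eps$ with $0<\eps<1$.
\begin{enumerate}
\item[(i)] Let $s$ be a zero of $\zeta$ or a pole of some $\eta_{x,y}$, with $\Re s\ge\sigma_0$. Then
$$
s\in\R\qquad\text{or}\qquad\bigl|\Re s-\tfrac12\bigr|\le C\eps .
$$
\item[(ii)] Let $s_0\ge s_1\ge\cdots$ be the zeros of $\zeta$ with $\Re s>\frac12+C\sqrt\eps$, repeated with multiplicity. There are at most $|\chi(\Sigma)|$ of them, and
$$
|s_j(1-s_j)-\lambda_j|\le C'\eps .
$$
Conversely, $s_j$ exists as soon as $\lambda_j<\frac14-C'\eps$.
\item[(iii)] Let $\mathcal N(T)$ be the operator whose kernel is the number of geodesic arcs from $x$ to $y$ of length at most $T$. If $\theta>\frac12+C\eps$ and $\zeta(\theta)\neq0$, then
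$$
\mathcal N(T)=\sum_{s>\theta,\ \zeta(s)=0}e^{sT}\,\Pi_s+O_{L^2\to L^2}\bigl(e^{\theta T}\bigr),
$$
where the sum is finite and each $\Pi_s$ is a nonnegative operator of finite rank.
\end{enumerate}
\end{theo}

The constants $C,C'$ do not depend on the genus, the injectivity radius or the derivatives of $\kappa$, and (i) allows no exceptions. The example $\kappa=-1+\eps$ shows that the order $\eps$ in (i) is optimal. If $\lambda_1\ge\frac14-O(\eps)$, then the only zero with $\Re s>\frac12+O(\sqrt\eps)$ is the entropy. This applies to all pinched metrics conformal to the hyperbolic surfaces of Hide and Magee \cite{HM}, once the genus is large.

Uniformity also allows us to pass to surfaces with boundary, for which Chaubet \cite{Ch} proved that $\eta_{x,y}$ is meromorphic.

\begin{theo}\label{thm:boundary}
There is an absolute constant $C$ with the following property. Let $\Sigma$ be a compact oriented surface with totally geodesic boundary and $-1\le\kappa\le-1+\eps$, where $0<\eps<1$. Then for $x\ne y$, all the poles of $\eta_{x,y}$ with $\Re s>\frac12+C\eps$ are real.
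\end{theo}

Both results rest on an exact formula, which needs neither pinching nor hyperbolicity. It involves three operators defined in \S\ref{subsec:P}: the trace-free Hessian $D$, a skew-adjoint compression $B$ of the geodesic vector field, and a Fourier multiplier $1\le\cC\le4/3$.

\begin{theo}\label{thm:formula}
Let $\Sigma$ be a closed connected oriented surface without conjugate points. Then $\eta(s)$ extends meromorphically to $\{\Re s>0\}$, and $\eta(s)=2\pi P(s)^{-1}$ with
\begin{equation}\label{eq:P}
P(s)=s^2+\kappa-\frac32\Delta+\frac4s\,D^*(B+s\cC)^{-1}D .
\end{equation}
The operator $P(s)$ is self-adjoint for $s>0$. The poles of $\eta(s)$ with $\Re(s^2)>\frac12\max(-\kappa)$ are real and simple. List them as $s_0\ge s_1\ge\cdots$, repeated according to the rank of the residue, and let $\nu_0\le\nu_1\le\cdots$ be the eigenvalues of $-\frac32\Delta+\kappa$. Then $s_j^2\le-\nu_j$.
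\end{theo}

\begin{theo}\label{thm:zero}
Assume moreover that $\chi(\Sigma)<0$ and that the geodesic flow is ergodic for the Liouville measure. Then, as $s\to0^+$, the operator $\eta(s)$ converges in norm to the operator with constant kernel $1/\chi(\Sigma)$.
\end{theo}

In negative curvature the identity $\eta_{x,y}(0)=1/\chi(\Sigma)$ is due to Dang and Rivi\`ere \cite{DR} for closed surfaces, and to Chaubet \cite{Ch} for surfaces with boundary. By the ergodicity theorem of the recent preprint \cite{RRW}, Theorem \ref{thm:zero} covers all nonpositively curved surfaces with $\chi(\Sigma)<0$.

In constant curvature, Theorem \ref{thm:main} goes back to Selberg \cite{Se} and Huber \cite{Hu}, and Theorem \ref{thm:boundary} to the spectral theory of Patterson \cite{Pa}. In variable curvature, Dolgopyat's estimate \cite{Do} gives a zero-free strip whose width depends on the metric \cite{PS}. The closest results to ours are those of Tsujii \cite{Ts} and Faure--Tsujii \cite{FT}, who describe the resonances in the limit $|\Im s|\to\infty$. For a fixed surface their bands are sharper than ours, but they leave a finite set of exceptions whose number and position are not controlled. To our knowledge it was not known that the exceptional zeros are real, nor that their number is bounded by the topology. We have not tried to compute the constants $C$ and $C'$.

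As in \cite{DR,Ch}, we express $\eta(s)$ through the resolvent of the flow on one-forms. We then expand in Fourier modes along the fibers, following Guillemin and Kazhdan \cite{GK}. On hyperbolic surfaces, the modes of a resonant state obey a two-term recursion, because the state is invariant under the horocycle flow \cite{DFG,GHW}. In variable curvature a horocyclic invariance persists \cite{FG}, but the horocyclic vector field is not smooth. We use instead the fact that the one-form is closed along the contact planes, which is a smooth equation and does not involve $\kappa$. The resulting formula \eqref{eq:P} is an analogue of the Ihara--Bass formula for graphs \cite{Ba}, and the reality statement in Theorem \ref{thm:formula} is an analogue of a theorem of Kotani and Sunada \cite{KS}.

\section{Geometric and analytic preliminaries}

Until \S\ref{sec:boundary}, the surface is closed. We write $s=\sigma+it$ throughout.

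\subsection{Structural forms}
Let $\pi:M\to\Sigma$ be the unit tangent bundle and $(\varphi_\tau)$ the geodesic flow. We use the frame $(X,H,V)$ and the dual frame $(\alpha,\beta,\psi)$ of \cite[\S2.2]{Ch}, where $X$ generates $\varphi_\tau$ and $V$ generates the rotations of the fibers. Functions on $\Sigma$ are identified with their pullbacks to $M$. We have
\begin{equation}\label{eq:comm}
[V,X]=H,\quad[V,H]=-X,\quad[X,H]=\kappa V,\qquad\Lie_X\beta=\psi,\quad\Lie_X\psi=-\kappa\beta .
\end{equation}
The three vector fields preserve the Liouville measure, which we normalize so that $\pi^*$ is an isometry on $L^2$. Scalar products are antilinear in the second variable. Let $J_\tau(z)$ solve $\ddot J_\tau+\kappa(\varphi_\tau z)J_\tau=0$ with $J_0=0$ and $\dot J_0=1$. Then
\begin{equation}\label{eq:jacobi}
V(\phi\circ\varphi_\tau)=J_\tau\,(H\phi)\circ\varphi_\tau+\dot J_\tau\,(V\phi)\circ\varphi_\tau,\qquad\phi\in C^\infty(M).
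\end{equation}

\subsection{Fourier modes}
A distribution $F$ on $M$ decomposes as $\sum_{k\in\Z}F_k$ with $VF_k=ikF_k$, and $F_0$ is a distribution on $\Sigma$. Set $X_\pm=\frac12(X\mp iH)$. By \eqref{eq:comm}, $X_\pm$ maps the mode $k$ to the mode $k\pm1$. Moreover $X_+^*=-X_-$, and on the mode $0$ we have $4X_-X_+=4X_+X_-=\Delta$, see \cite{GK}. If $w=(w_k)$ is a sequence, we write $wF=\sum w_kF_k$.

\subsection{The resolvent}\label{subsec:resolvent}
The one-forms annihilated by $\iota_X$ can be written $F\psi-G\beta$. On such forms set $R(s)=\int_0^\infty e^{-s\tau}\varphi_{-\tau}^*\,\dd\tau$ for large $\sigma$. When $\kappa<0$ we use the following facts from \cite{DZ16,DZ17}.

The family $R(s)$ continues meromorphically to $\mathbb C$, as a map from smooth forms to currents with wavefront set in the dual unstable bundle $E_u^*$. Its polar parts have finite rank. In $\{\sigma>0\}$ the function $\zeta$ is holomorphic, and its order at a point is the rank of the residue of $R$ there. For $\sigma>0$, the scalar resolvents $(\pm X+s)^{-1}$ on $L^2(M)$ map smooth functions to functions with wavefront set in $E_u^*$ and $E_s^*$ respectively.

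No nonzero covector in $E_u^*\cup E_s^*$ annihilates $V$. Hence all these distributions have smooth Fourier modes, and $V$ is elliptic on their wavefront sets. Finally $\eta_{x,y}(s)$ is a pairing of $R(s)$ with the fibers over $x$ and $y$ \cite{DR}, so its poles are poles of $R$.

\section{The inverse of the Poincar\'e series}

In this section we prove Theorem \ref{thm:formula} and relate the poles of $\eta(s)$ to the zeros of $\zeta$.

\subsection{A transport system}
Let $f',f\in C^\infty(M)$ and $F\psi-G\beta=R(s)(f'\psi-f\beta)$. By \eqref{eq:comm},
\begin{equation}\label{eq:system}
(X+s)F=G+f',\qquad(X+s)G+\kappa F=f .
\end{equation}
Put $Q=HF+VG$. The curvature terms cancel when we commute $X$ with $H$ and $V$, and we get $(X+s)Q=Hf'+Vf$. The modes of $Q$ are $Q_k=i(X_+F_{k-1}-X_-F_{k+1}+kG_k)$. Eliminating $G_k$ with the first equation of \eqref{eq:system} gives
\begin{equation}\label{eq:three}
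(k+1)X_+F_{k-1}+(k-1)X_-F_{k+1}+skF_k=kf'_k-iQ_k .
\end{equation}

Now take $f'=0$ and $f\in C^\infty(\Sigma)$. Then $Q=0$, and therefore
\begin{equation}\label{eq:ladder}
2X_+F_k=-kG_{k+1}-sF_{k+1},\qquad2X_-F_{k+1}=(k+1)G_k-sF_k,\qquad k\in\Z .
\end{equation}
In particular, with $u=F_0$,
\begin{equation}\label{eq:low}
F_{\pm1}=-\frac2sX_\pm u,\qquad sG_0=s^2u-\Delta u .
\end{equation}
For large $\sigma$, \eqref{eq:jacobi} gives $F=\int_0^\infty e^{-s\tau}|J_{-\tau}|\,f\circ\varphi_{-\tau}\,\dd\tau$ when there are no conjugate points. Since $|J_{-\tau}|$ is the Jacobian of the exponential map in polar coordinates, we obtain
\begin{equation}\label{eq:etaF}
\eta(s)f=2\pi F_0 .
\end{equation}

\subsection{The operator $P(s)$}\label{subsec:P}
Let $\mathcal K\subset L^2(M)$ be the closed span of the modes $|k|\ge2$. Let $B$ be $X$ followed by the projection onto these modes, with its maximal domain in $\mathcal K$. The operators $e^{\rho(X^2+H^2+V^2)}$ commute with $V$. By Friedrichs' lemma, their commutators with $X$ tend to $0$ strongly as $\rho\to0$. Thus the smooth elements of $\mathcal K$ form a core, and $B$ is skew-adjoint.

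Let $\cC$ be the multiplier $k^2/(k^2-1)$ on $\mathcal K$. Then $B+s\cC$ is invertible for $\sigma>0$. For $u\in C^\infty(\Sigma)$ set
$$
Du=(X_+^2-X_-^2)u,\qquad\Psi_su=\frac2s(B+s\cC)^{-1}Du .
$$
Let $\Psi^e$ and $\Psi^o$ be the sums of the even and of the odd modes of $\Psi_su$, and put
$$
A_e=\langle\cC\Psi^e,\Psi^e\rangle,\qquad A_o=\langle\cC\Psi^o,\Psi^o\rangle .
$$

\begin{lemm}\label{lem:form}
The quadratic form $p_s(u)=\langle P(s)u,u\rangle$ of the operator \eqref{eq:P} is
\begin{equation}\label{eq:form}
p_s(u)=s^2\|u\|^2+\langle\kappa u,u\rangle+\tfrac32\|\dd u\|^2+\bar s^2A_e+|s|^2A_o .
\end{equation}
\end{lemm}

\begin{proof}
The operator $B$ exchanges parities and $Du$ is even. So $B\Psi^o+s\cC\Psi^e=\frac2sDu$ and $B\Psi^e+s\cC\Psi^o=0$. The last term of \eqref{eq:P} therefore contributes
$$
2\langle\Psi^e,Du\rangle=\bar s\langle\Psi^e,B\Psi^o+s\cC\Psi^e\rangle=|s|^2A_o+\bar s^2A_e .\qedhere
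$$
\end{proof}

Let $\cV$ be the completion of $C^\infty(\Sigma)$ for the norm $\|u\|_{H^1}+\|\Psi_1u\|$. It embeds in $H^1(\Sigma)$ because $B+\cC$ is injective on its maximal domain, and it contains $H^2(\Sigma)$. By the resolvent identity, replacing $\Psi_1$ by $\Psi_s$ gives an equivalent norm. By Lemma \ref{lem:form} and polarization, $P(s):\cV\to\cV^*$ is then a holomorphic family on $\{\sigma>0\}$. Moreover
$$
\Re\bigl(s\,p_s(u)\bigr)\ge\sigma\Bigl(\tfrac32\|\dd u\|^2+|s|^2(A_e+A_o)\Bigr)-C_s\|u\|^2 .
$$
Since $\cV\subset L^2$ is compact, $P(s)$ is Fredholm of index $0$. It is invertible for large real $s$, so $P(s)^{-1}$ is meromorphic on $\{\sigma>0\}$.

\begin{prop}\label{prop:inverse}
If $\Sigma$ has no conjugate points, then $\eta(s)=2\pi P(s)^{-1}$.
\end{prop}

\begin{proof}
Let $\sigma$ be so large that $F$ is of class $C^3$, and let $u=F_0$ and $\Psi=\sum_{|k|\ge2}F_k/k$. Dividing \eqref{eq:three} by $k^2-1$ and using \eqref{eq:low}, we find
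$$
(B+s\cC)\Psi=-X_+F_1+X_-F_{-1}=\frac2sDu ,
$$
so that $\Psi=\Psi_su$. The first equation of \eqref{eq:system} and \eqref{eq:low} give $G_{\pm1}=X_\mp F_{\pm2}-X_\pm u$. The mode $0$ of the second equation then reads
$$
f=X_-G_1+X_+G_{-1}+sG_0+\kappa u=2D^*\Psi-\tfrac32\Delta u+s^2u+\kappa u=P(s)u .
$$
We conclude by \eqref{eq:etaF}.
\end{proof}

\subsection{Real poles}\label{subsec:real}
For $s>0$ the form $p_s$ is real, closed and bounded below. It defines a self-adjoint operator on $L^2(\Sigma)$ with compact resolvent, whose eigenvalues we denote by $\mu_0(s)\le\mu_1(s)\le\cdots$. From \eqref{eq:form} we have, for complex $s$,
\begin{equation}\label{eq:flux}
\Im p_s(u)=2\sigma t\,\bigl(\|u\|^2-A_e\bigr).
\end{equation}
By the Cauchy--Riemann equations, it follows that
\begin{equation}\label{eq:slope}
\partial_sp_s(u)=2s\bigl(\|u\|^2-A_e\bigr),\qquad s>0 .
\end{equation}

We recall two facts from analytic perturbation theory \cite[Chapter VII]{Kato}. The functions $\mu_j$ are piecewise analytic, and their one-sided derivatives are values of $\partial_sp_s$ at unit eigenvectors. If $\partial_sp_s$ is positive definite on $\ker P(s)\neq0$, then $P^{-1}$ has a simple pole at $s$, with a nonnegative residue of rank $\dim\ker P(s)$.

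\begin{proof}[Proof of Theorem \ref{thm:formula}]
It remains to locate the poles. Let $K=\max(-\kappa)$, and let $u\in\ker P(s)$ be a unit vector. If $t\ne0$, then $A_e=1$ by \eqref{eq:flux}, and the real part of \eqref{eq:form} gives $2\Re(s^2)\le K$.

If $t=0$, then \eqref{eq:form} gives $s^2(1+A_e)\le K$. When $s^2>K/2$ this forces $A_e<1$, so \eqref{eq:slope} is positive and the pole is simple. On $(\sqrt{K/2},\infty)$, each $\mu_j$ thus has at most one zero, where it increases, and this zero is $s_j$. Finally $\mu_j(s)\ge s^2+\nu_j$ by \eqref{eq:form} and the min-max principle.
\end{proof}

\begin{rem}
For $s$ larger than the volume entropy $h$, the operator $\eta(s)$ is bounded, so $P(s)>0$. Testing on the constant function gives $h^2\,\vol(\Sigma)\ge-2\pi\chi(\Sigma)$, which is Katok's inequality \cite{Ka}.
\end{rem}

\subsection{Zeros of the zeta function}

\begin{lemm}\label{lem:L2}
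Assume $\kappa<0$, and let $F\psi-G\beta=R(s)(f'\psi-f\beta)$ with $f',f\in C^\infty(M)$. Then $\Psi=\sum_{|k|\ge2}F_k/k$ is meromorphic on $\{\sigma>0\}$ with values in $L^2(M)$.
\end{lemm}

\begin{proof}
For large $\sigma$, \eqref{eq:three} gives
$$
\Psi=(B+s\cC)^{-1}\Bigl(-X_+F_1+X_-F_{-1}+\sum_{|k|\ge2}\frac{kf_k'-iQ_k}{k^2-1}\Bigr).
$$
Here $Q=(X+s)^{-1}(Hf'+Vf)$ is holomorphic on $\{\sigma>0\}$ with values in $L^2$. By \S\ref{subsec:resolvent}, the modes $F_{\pm1}$ are meromorphic with values in $C^\infty$. The identity therefore continues to $\{\sigma>0\}$.
\end{proof}

\begin{prop}\label{prop:zeta}
Assume $\kappa<0$. In $\{\sigma>0\}$, the families $R(s)$ and $\eta(s)$ have the same poles, with the same orders. These poles are the zeros of $\zeta$. At a simple pole, the order of vanishing of $\zeta$ is the rank of the residue of $\eta$.
\end{prop}

\begin{proof}
Let $Z$ be the leading Laurent coefficient of $R$ at a pole, and let $F\psi-G\beta$ be in its range. Then \eqref{eq:system} holds with $f'=f=0$. Also $Q=0$, because $Q$ has no pole, and $\Psi\in L^2$ by Lemma \ref{lem:L2}. If $F_0=0$, then $F_{\pm1}=0$ by \eqref{eq:low}. Hence $(B+s\cC)\Psi=0$, so that $F=G=0$. Thus $F\psi-G\beta\mapsto F_0$ is injective on the range of $Z$.

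Write $Z\omega=\sum_i\omega_i\int_M\alpha\wedge\omega_i^*\wedge\omega$, where the families $(\omega_i)$ and $(\omega_i^*)$ are linearly independent. Under the pairing $\int_M\alpha\wedge\cdot\wedge\cdot$, the transpose of $R$ is the resolvent of $-X$. The antipodal map of the fibers reverses $X$ and preserves $\psi$, so the same injectivity holds on the span of the $\omega_i^*$. By \eqref{eq:etaF}, the corresponding Laurent coefficient of $\eta$ has a kernel proportional to $\sum_i\omega_i(V)_0\otimes\omega_i^*(V)_0$. It thus has the same rank as $Z$, and we conclude by \S\ref{subsec:resolvent}.
\end{proof}

\section{Limit of the Poincar\'e series at the origin}

In this section we prove Theorem \ref{thm:zero}. Let $s_n\to0^+$, and let $u_n$ be unit vectors such that $p_{s_n}(u_n)$ is bounded above. We claim that every limit point of $(u_n)$ in $L^2$ is constant.

By \eqref{eq:form}, after extraction, $u_n\to u$ strongly in $L^2$ and weakly in $H^1$, and the odd part of $s_n\Psi_{s_n}u_n$ converges weakly to some $w\in\mathcal K$. In the limit, the modes $|k|\ge2$ of $Xw$ add up to $2Du$. The odd function
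$$
\widetilde w=w-2X_+u+2X_-u\in L^2(M)
$$
therefore satisfies $X\widetilde w=0$. Indeed the modes $|k|\ge2$ of $X\widetilde w$ cancel, and its mode $0$ is $2[X_+,X_-]u=0$. By ergodicity $\widetilde w$ is constant, hence zero. So $X_\pm u=0$, and the claim follows.

The span of the first two eigenfunctions of $P(s)$ contains a unit vector of mean zero, so the claim gives $\mu_1(s)\to+\infty$. Next,
$$
\mu_0(s)\le\frac{p_s(1)}{\vol(\Sigma)}=s^2+\frac{2\pi\chi(\Sigma)}{\vol(\Sigma)} .
$$
By the claim, the first eigenprojector converges to the projector onto the constants. Since $p_s(u)\ge\langle\kappa u,u\rangle$, we get $\mu_0(s)\to2\pi\chi(\Sigma)/\vol(\Sigma)$. Hence $\eta(s)=2\pi P(s)^{-1}$ converges in norm to the operator $f\mapsto\chi(\Sigma)^{-1}\int_\Sigma f$. \qed

\section{Poles for pinched surfaces}

From now on $-1\le\kappa\le-1+\eps$ and $\sigma_0\le\sigma\le2$, and we set $\delta=\sigma-\frac12$. The constants $C,c>0$ depend only on $\sigma_0$. Note that $0\le J_\tau,\dot J_\tau\le e^\tau$ for $\tau\ge0$, so the series $\eta(s)$ converges for $\sigma>1$. We may assume that $\eps$ is small, since otherwise Theorem \ref{thm:main} is trivial for large constants. The main estimate is the following.

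\begin{prop}\label{prop:main}
If $t\ne0$ and $|\delta|>C\eps$, then $s$ is not a pole of $\eta$, and
$$
\|\eta(s)\|_{L^2\to L^2}\le\frac{C}{|\delta|}\max\bigl(|t|^{-1},|t|^{-1/4}\bigr).
$$
\end{prop}

It suffices to prove the bound when $s$ is not a pole. Fix $f\in C^\infty(\Sigma)$, let $F\psi-G\beta=-R(s)(f\beta)$, and let $u=F_0=P(s)^{-1}f$. All the modes of $F$ and $G$ are smooth. By Lemma \ref{lem:L2}, the function $\sum_{|k|\ge2}F_k/k$ is in $L^2$, and it equals $\Psi_su$. Hence $F\in H^{-1}(M)$. Since $VG=-HF$ and $V$ is elliptic on the wavefront set of $G$, we also have $G\in H^{-1}(M)$.

\subsection{Quadratic identities}
Set $E=G-F$. It solves
\begin{equation}\label{eq:E}
(X+s+1)E=f-(1+\kappa)F,\qquad0\le1+\kappa\le\eps .
\end{equation}
For $k\in\Z$ and real $m\ge1$, define
$$
a_k=\|F_k\|^2,\quad d_k=\langle E_k,F_k\rangle,\qquad N_m^2=\sum_{k\in\Z}\frac{a_k}{1+k^2/m^2},\qquad\cE_m=\eps N_m^2+N_m\|f\| .
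$$
Insert \eqref{eq:ladder} in the identity $\langle X_+F_k,F_{k+1}\rangle=-\langle F_k,X_-F_{k+1}\rangle$. The real and imaginary parts are
\begin{align}
(k+\sigma)a_{k+1}-(k+1-\sigma)a_k&=(k+1)\Re d_k-k\Re d_{k+1},\label{eq:re}\\
t\,(a_{k+1}-a_k)&=-(k+1)\Im d_k-k\Im d_{k+1}.\label{eq:im}
\end{align}
If $t\neq0$, they combine into
\begin{equation}\label{eq:delta}
\delta\,(a_k+a_{k+1})=(k+1)\Re d_k-k\Re d_{k+1}+\frac{k+\frac12}{t}\bigl((k+1)\Im d_k+k\Im d_{k+1}\bigr).
\end{equation}
When $\kappa=-1$ and $f=0$, all the $d_k$ vanish, and \eqref{eq:delta} is Selberg's theorem. Our task is to show that suitable averages of the $d_k$ are small.

Complex conjugation replaces $s$ by $\bar s$ and $k$ by $-k$. Each estimate that we prove for $k\ge0$ therefore also holds for $k\le0$.

\subsection{Averages of $d_k$}
For $\phi\in C^\infty(M)$ put
$$
\widehat\phi=\int_0^\infty e^{-(\bar s+1)\tau}\phi\circ\varphi_\tau\,\dd\tau .
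$$

\begin{lemm}\label{lem:basic}
Suppose that $H\phi=(X+s)\phi_1+\phi_2$ with $\phi_1,\phi_2\in L^2(M)$. Then
$$
\bigl|\langle E,\phi\rangle-\langle f,\widehat\phi\rangle\bigr|\le C\eps N_m\Bigl(\|\phi\|+\frac{\|V\phi\|+\|\phi_1\|+\|\phi_2\|}{m}\Bigr).
$$
\end{lemm}

\begin{proof}
We have $E\in H^{-1}$ and $\|\phi\circ\varphi_\tau\|_{H^1}=O(e^\tau)$. Integrating the derivative of $e^{-(s+1)\tau}\langle E,\phi\circ\varphi_\tau\rangle$ and using \eqref{eq:E}, we get $\langle E,\phi\rangle=\langle f-(1+\kappa)F,\widehat\phi\rangle$. Multiplication by $1+\kappa$ preserves each mode, so
$$
|\langle(1+\kappa)F,\widehat\phi\rangle|\le\eps N_m\bigl(\|\widehat\phi\|+m^{-1}\|V\widehat\phi\|\bigr).
$$
Clearly $\|\widehat\phi\|\le\|\phi\|$. To compute $V\widehat\phi$ we use \eqref{eq:jacobi}. As $X\phi_1\in L^2$ and $J_0=0$, the term containing $\phi_1$ can be integrated by parts in $\tau$, which gives
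$$
V\widehat\phi=\int_0^\infty e^{-(\bar s+1)\tau}\Bigl[\dot J_\tau\,(V\phi)\circ\varphi_\tau+J_\tau\,\phi_2\circ\varphi_\tau+\bigl((2\sigma+1)J_\tau-\dot J_\tau\bigr)\phi_1\circ\varphi_\tau\Bigr]\dd\tau .
$$
The frequency $t$ has disappeared from the bracket. Hence $\|V\widehat\phi\|\le C(\|V\phi\|+\|\phi_1\|+\|\phi_2\|)$.
\end{proof}

Write $\nabla w_k=w_{k+1}-w_k$. We call a sequence $(w_k)_{k\in\Z}$ \emph{$m$-admissible} if it is supported in $[0,10m]$ and
$$
|\nabla^jw_k|\le\frac{(1+|k|)^{1-j}}{m},\qquad j=0,1,2 .
$$

\begin{lemm}\label{lem:key}
\begin{enumerate}
\item[(a)] If $|s|\le4m^2$ and $w$ is $m$-admissible, then $\bigl|\sum_kw_kd_k\bigr|\le C\cE_m$.
\item[(b)] If $|s|\le4$, then $\sum_{|k|\le10m}|d_k|\le C\cE_m$.
\end{enumerate}
\end{lemm}

\begin{proof}
We estimate $\langle E,\phi\rangle=\sum\bar w_kd_k$ for $\phi=wF$. In case (b), $w$ is any sequence supported in $[0,10m]$ with $|w_k|\le1$. In both cases $\|\phi\|\le CN_m$ and $\|V\phi\|\le CmN_m$.

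Let $W_k=kw_k$ and
$$
Z_k=-i\sum_{n\ge0}(W_{k-2n}+W_{k-2n-2}),
$$
so that $Z_k=0$ for $k\le0$ and $Z_{k+1}-Z_{k-1}=-i(W_{k+1}+W_{k-1})$. Put $z_k=Z_k/k$ and $z_0=0$. By \eqref{eq:ladder},
\begin{align*}
\bigl(H(wF)\bigr)_k&=-\tfrac i2(W_{k+1}+W_{k-1})G_k+\tfrac{is}2(w_{k+1}-w_{k-1})F_k,\\
\bigl((X+s)(zF)\bigr)_k&=\tfrac12(Z_{k+1}-Z_{k-1})G_k-\tfrac s2(\nabla^2z_{k-1})F_k .
\end{align*}
The coefficients of $G_k$ agree. Therefore $H\phi=(X+s)(zF)+z'F$, where
$$
z'_k=\tfrac s2\bigl(i(w_{k+1}-w_{k-1})+\nabla^2z_{k-1}\bigr).
$$
We claim that
\begin{equation}\label{eq:z}
|z_k|+|z_k'|\le\frac{Cm^2}{|k|+m}.
\end{equation}
In case (b) we have $|Z_k|\le C\min(|k|,m)^2$ and $|s|\le4$, and \eqref{eq:z} follows. In case (a) we have $|\nabla^jW_k|\le C(1+|k|)^{2-j}/m$, and summing gives
$$
|\nabla^jZ_k|\le\frac Cm\min(1+|k|,m)^{3-j},\qquad j=0,1,2 .
$$
This yields the bound on $z_k$, and also $|\nabla^2z_{k-1}|\le C/(|k|+m)$. The same bound holds for $w_{k+1}-w_{k-1}$. As $|s|\le4m^2$, we obtain \eqref{eq:z}.

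By \eqref{eq:z}, $\|zF\|+\|z'F\|\le CmN_m$. We conclude by Lemma \ref{lem:basic}, since $|\langle f,\widehat\phi\rangle|\le CN_m\|f\|$.
\end{proof}

Fix smooth functions $\varrho_1,\varrho_2,\varrho_3:\R\to[0,1]$. They are equal to $1$ on $[\frac32,\frac52]$, $[1,3]$ and $[-1,2]$, and supported in $(1,3)$, $(\frac12,4)$ and $(-2,3)$, respectively. The weights built from them below are all constant multiples of admissible sequences. Set $I_m=\sum_{m\le|k|\le3m}a_k$.

\begin{lemm}\label{lem:tail}
If $|s|\le4m^2$, then $m^2\sum_{|k|>3m}a_k/k^2\le C(I_m+\cE_m)$.
\end{lemm}

\begin{proof}
Let $x_k=a_k+\Re d_k$. For $k\ge1$, equation \eqref{eq:re} says that
$$
\frac{x_k}{k}-\frac{x_{k+1}}{k+1}=\sigma\,\frac{a_k+a_{k+1}}{k(k+1)} ,
$$
so $x_k/k$ converges. Its limit is $0$. Indeed, as $n\to\infty$ we have $N_n^2=o(n^2)$ by dominated convergence, so $\sum\varrho_1(k/n)x_k=o(n^2)$ by Lemma \ref{lem:key}(a). Hence
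$$
\sigma k\sum_{j\ge k}\frac{a_j+a_{j+1}}{j(j+1)}=a_k+\Re d_k,\qquad k\ge1 .
$$
Multiply by $\varrho_1(k/m)$, sum over $k$, and apply Lemma \ref{lem:key}(a).
\end{proof}

\subsection{High frequencies}
We prove Proposition \ref{prop:main} for $|t|\ge1$. Take $m=|t|^{1/2}$.

Let $\gamma$ be a finitely supported sequence with $\gamma_k=0$ for $k<0$. Summing \eqref{eq:im} against $\gamma$ gives
\begin{equation}\label{eq:abel}
\sum_k(\gamma_k-\gamma_{k-1})a_k=\frac1t\sum_k\bigl((k+1)\gamma_k+(k-1)\gamma_{k-1}\bigr)\Im d_k .
\end{equation}
First choose $\gamma_k=(k+1)\varrho_3((k+1)/m)$ for $k\ge0$. Then $\gamma_k-\gamma_{k-1}$ is bounded, equals $1$ for $0\le k\le m$, and vanishes for $k\ge3m$. The weight on the right has size $(1+k)^2/m^2$ and is admissible up to a constant. Thus $\sum_{|k|\le m}a_k\le C(I_m+\cE_m)$. Together with Lemma \ref{lem:tail}, this gives
\begin{equation}\label{eq:N}
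N_m^2\le C(I_m+\cE_m).
\end{equation}

Next we sum \eqref{eq:delta} against $\varrho_2(k/m)$. Since $|t|=m^2$, the resulting weights in front of $\Re d_k$ and $\Im d_k$ are admissible up to a constant. Hence $|\delta|I_m\le C\cE_m$, and by \eqref{eq:N},
$$
|\delta|N_m^2\le C\bigl(\eps N_m^2+N_m\|f\|\bigr).
$$
If $|\delta|>2C\eps$, we get $N_m\le2C\|f\|/|\delta|$.

Finally choose $\gamma_k=\varrho_3(k/m)$ for $k\ge0$ in \eqref{eq:abel}. The left side is $a_0+O(N_m^2/m)$. The weight on the right is $O(1/m)$ times an admissible sequence. Therefore
$$
\|u\|^2=a_0\le\frac Cm\bigl(N_m^2+\cE_m\bigr)\le\frac{C\|f\|^2}{\delta^2|t|^{1/2}} ,
$$
which is the desired bound.

\subsection{Low frequencies}
The identity \eqref{eq:delta} degenerates as $t\to0$, so we use \eqref{eq:flux} instead. Recall that $A_e=\sum a_k/(k^2-1)$, where the sum is over the nonzero even integers.

\begin{lemm}\label{lem:lowfreq}
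There is a function $b$ on $[\sigma_0,2]$, with $b\ge c$, such that for $|t|\le1$,
\begin{equation}\label{eq:krein}
\|u\|^2-A_e=b(\sigma)\,\delta\,\|u\|^2+O\bigl(\eps\|u\|^2+\|u\|\|f\|+\|f\|^2\bigr).
\end{equation}
\end{lemm}

\begin{proof}
Let $T_m=N_m^2/m^2=\sum a_k/(k^2+m^2)$. Since $\eps$ is small, Lemma \ref{lem:tail} gives
$$
T_m\le\frac C{m^2}\Bigl(\sum_{|k|\le3m}a_k+\|f\|^2\Bigr)\le C(T_m-T_{2m})+\frac{C\|f\|^2}{m^2},\qquad m\ge1 .
$$
So $T_{2m}\le(1-c)T_m+Cm^{-2}\|f\|^2$. Iterating, we get $T_m\le Cm^{-c}(T_1+\|f\|^2)$ when $m$ is a power of $2$. Summing Lemma \ref{lem:key}(b) over these $m$ gives
\begin{equation}\label{eq:sumd}
\sum_k\frac{|d_k|}{1+k^2}\le C\cE,\qquad\text{where}\quad\cE=\eps T_1+\|f\|\,T_1^{1/2}+\|f\|^2 .
\end{equation}

For $k\ge1$ let
$$
q_k=\prod_{j=0}^{k-1}\frac{j+1-\sigma}{j+\sigma},\qquad e_k=a_k+\Re d_k-q_ka_0 .
$$
By \eqref{eq:re} we have $e_1=\Re(d_0/\sigma+d_1)$ and
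$$
(k+\sigma)e_{k+1}-(k+1-\sigma)e_k=\sigma\Re(d_k+d_{k+1}),\qquad k\ge1 .
$$
As $k+1-\sigma\ge0$, this implies
$$
\frac{|e_{k+1}|}{k+1}-\frac{|e_k|}k+\sigma\,\frac{|e_k|+|e_{k+1}|}{k(k+1)}\le\sigma\,\frac{|d_k|+|d_{k+1}|}{k(k+1)} .
$$
We sum over $k$ and use \eqref{eq:sumd}. The result is
\begin{equation}\label{eq:compare}
\sum_{k\neq0}\frac{|a_k-q_{|k|}a_0|}{k^2}\le C\cE .
\end{equation}
Since $|q_k|\le Ck^{1-2\sigma_0}$, we deduce $T_1\le C(a_0+\cE)$, and hence $T_1\le C(a_0+\|f\|^2)$. So $\cE$ is bounded by a constant times the error term in \eqref{eq:krein}.

The numbers $1/(k^2-1)$, for $k$ even and nonzero, add up to $1$. Therefore \eqref{eq:compare} gives
$$
a_0-A_e=a_0\sum_{k\ \mathrm{even},\ k\neq0}\frac{1-q_{|k|}}{k^2-1}+O(\cE).
$$
Every term of this sum has the sign of $\delta$, and $1-q_2=4\delta/(\sigma^2+\sigma)$. The lemma follows.
\end{proof}

Let $0<|t|\le1$. By \eqref{eq:flux}, $\bigl|\|u\|^2-A_e\bigr|\le C\|u\|\|f\|/|t|$. If $|\delta|>C\eps$, Lemma \ref{lem:lowfreq} then gives $\|u\|\le C\|f\|/|t\delta|$. This completes the proof of Proposition \ref{prop:main}. With Proposition \ref{prop:zeta} and \S\ref{subsec:resolvent}, it proves Theorem \ref{thm:main}(i).

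\subsection{Comparison with the Laplacian}
Let now $s\in[\frac12,2]$ be real. The estimate \eqref{eq:krein} extends to every $u$ in the domain of $P(s)$, with $f=P(s)u$. This follows by density if $s$ is not a pole, and then in general by continuity in $s$ of the resolvent of $P(s)$. By \eqref{eq:slope}, the one-sided derivatives of the eigenvalues satisfy
\begin{equation}\label{eq:muprime}
\mu_j'(s)\ge c\delta-C\bigl(\eps+|\mu_j(s)|\bigr)\qquad\text{whenever }|\mu_j(s)|\le1 .
\end{equation}
In the same way, $\partial_sp_s$ is positive definite on $\ker P(s)$ when $\delta>C\eps$. As in \S\ref{subsec:real}, the poles in $(\frac12+C\eps,\infty)$ are thus simple, with nonnegative residues. By Proposition \ref{prop:zeta}, the zero $s_j$ of $\zeta$ is the unique zero of $\mu_j$ in this interval.

\begin{lemm}\label{lem:inertia}
There is $C_1$ such that, for $s\in[\frac12,1]$ and all $j$:
\begin{enumerate}
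\item[(a)] if $\mu_j(s)\le-C_1\eps$, then $\lambda_j<s(1-s)$;
\item[(b)] if $\lambda_j\le s(1-s)-C_1\eps$, then $\mu_j(s)<0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $L=-\Delta-s(1-s)$, so that $Lu=sE_0$ by \eqref{eq:low}. For $\phi\in C^\infty(\Sigma)$, let $S\phi\in C^\infty(\Sigma)$ be the mode $0$ of $\widehat\phi$. The operator $S$ has norm at most $1$ on $L^2(\Sigma)$, and it is symmetric by time reversal. We have $\langle S\phi,\phi\rangle=(s+1)\|\widehat\phi\|^2$ and $\|\phi\|^2=\langle\widehat\phi,(X+s+1)\phi\rangle$. Hence
\begin{equation}\label{eq:S}
\langle S\phi,\phi\rangle\ge c\,\|\phi\|^4/\|\phi\|_{H^1}^2 .
\end{equation}

By \eqref{eq:low} and \eqref{eq:form}, $N_1^2\le C\|u\|_s^2$, where $\|u\|_s^2=p_s(u)+2\|u\|^2$. We apply Lemma \ref{lem:basic} with $m=1$, $\phi_1=0$ and $\phi_2=H\phi$. Writing $p_s(\cdot,\cdot)$ for the sesquilinear form, we get
\begin{equation}\label{eq:intertwine}
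\bigl|\langle Lu,\phi\rangle-s\,p_s(u,S\phi)\bigr|\le C\eps\,\|u\|_s\|\phi\|_{H^1} .
\end{equation}
By density and continuity in $s$, this holds for all $u\in\cV$ and smooth $\phi$. If $u$ is in the domain of $P(s)$, it also holds for $\phi\in H^1$, with $p_s(u,S\phi)=\langle P(s)u,S\phi\rangle$.

(a) Let $\cW$ be the span of the first $j+1$ eigenfunctions of $P(s)$. On $\cW$ we have $p_s\le0$, so the $H^1$ norm and $\|\cdot\|_s$ are bounded by $C\|\cdot\|$. Let $u\in\cW$ be an eigenvector of the restriction of the form $L$ to $\cW$, with eigenvalue $l$. Let $f=P(s)u\in\cW$, so that $\|f\|\ge C_1\eps\|u\|$. By \eqref{eq:S} and \eqref{eq:intertwine},
$$
l\,\langle u,f\rangle=\langle Lu,f\rangle\ge c\|f\|^2-C\eps\|u\|\|f\|>0
$$
if $C_1$ is large. Since $\langle u,f\rangle<0$, we get $l<0$. So $L$ is negative definite on $\cW$, and (a) follows by min-max.

(b) Let $\cW$ be the span of the first $j+1$ eigenfunctions of $\Delta$. On $\cW$ we have $\|\phi\|_{H^1}\le C\|\phi\|$, and $\langle S\phi,\phi\rangle\ge c\|\phi\|^2$ by \eqref{eq:S}. Taking $u=S\phi$ in \eqref{eq:intertwine} shows that $\|S\phi\|_s\le C\|\phi\|$ on $\cW$.

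Diagonalize the form $s\,p_s(S\cdot,S\cdot)$ on $\cW$ with respect to the scalar product $\langle S\cdot,\cdot\rangle$. Let $\phi$ be an eigenvector, with eigenvalue $l$. Let $\phi'$ be the orthogonal projection of $S\phi$ onto $\cW$, so that $c\|\phi\|\le\|\phi'\|\le\|\phi\|$. By \eqref{eq:intertwine},
$$
l\,\|\phi'\|^2=s\,p_s(S\phi,S\phi')\le\langle L\phi',\phi'\rangle+C\eps\|\phi\|^2<0
$$
if $C_1$ is large. So $p_s$ is negative definite on $S\cW$, which has dimension $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\delta_j=s_j-\frac12>C_2\sqrt\eps$, where $C_2$ is large. Since $\mu_j(s_j)=0$, Lemma \ref{lem:inertia}(b) gives $\lambda_j>s_j(1-s_j)-C_1\eps$.

By \eqref{eq:muprime}, on $[s_j-\delta_j/2,s_j]$ we have $\mu_j'\ge c\delta_j$ as long as $|\mu_j|\le C_1\eps$. So $\mu_j(s')=-C_1\eps$ for some $s'$ with $0<s_j-s'\le C\eps/\delta_j$. Lemma \ref{lem:inertia}(a) then gives
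$$
\lambda_j<s'(1-s')\le s_j(1-s_j)+C\eps ,
$$
with $C$ independent of $C_2$.

In particular $\lambda_j<(1-\eps)/4$ if $C_2$ is large. By McKean's inequality \cite{Mc}, the bottom of the spectrum of the universal cover is at least $(1-\eps)/4$. By \cite{OR,BMM}, at most $|\chi(\Sigma)|$ eigenvalues of $-\Delta$ lie below that bottom. Hence $j<|\chi(\Sigma)|$.

Conversely, let $\lambda_j<\frac14-(C_2^2+C_1)\eps$. Then $\mu_j(\frac12+C_2\sqrt\eps)<0$ by Lemma \ref{lem:inertia}(b), while $\mu_j(2)>0$. So $s_j$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
We may assume $\theta<2$. The family $\mathcal N(T)$ is norm continuous, and its Laplace transform is $\eta(s)/s$. By Proposition \ref{prop:main}, this transform has norm $O(|t|^{-5/4})$ for $\theta\le\sigma\le2$ and $|t|\ge1$. We can therefore invert it on the line $\sigma=2$ and move the contour to $\sigma=\theta$. The poles we cross are real and simple, with nonnegative residues of finite rank.
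\end{proof}

\section{Poincar\'e series for surfaces with boundary}\label{sec:boundary}

We now prove Theorem \ref{thm:boundary}. Let $\Sigma'$ be the double of $\Sigma$. Since $\partial\Sigma$ is totally geodesic, the doubled metric agrees to second order along $\partial\Sigma$, in Fermi coordinates, with a smooth extension of $g$. Interpolating between the two in a thin collar outside $\Sigma$, we obtain a smooth metric on $\Sigma'$ which equals $g$ on $\Sigma$. Its curvature lies in an arbitrarily small neighborhood of $[-1,-1+\eps]$. After a rescaling arbitrarily close to the identity, Proposition \ref{prop:main} applies to $\Sigma'$ and to all its finite covers, with the same constants.

By Scott's theorem \cite{Sc}, $\pi_1(\Sigma)$ is the intersection of a decreasing sequence of finite index subgroups of $\pi_1(\Sigma')$. Let $\Sigma_n$ be the corresponding covers, and let $\eta_n(s)$ be their Poincar\'e series. Each $\Sigma_n$ contains an isometric copy of $\Sigma$.

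Fix $f,f'\in L^2(\Sigma)$. By convexity, a geodesic arc which is homotopic to a path in $\Sigma$, with the same endpoints, stays in $\Sigma$. So for large $\sigma$, dominated convergence gives
$$
\langle\eta_n(s)f,f'\rangle\longrightarrow\langle\eta(s)f,f'\rangle ,
$$
where $\eta(s)$ is the series of $\Sigma$. By Proposition \ref{prop:main}, the functions on the left are holomorphic on $\{\sigma>\frac12+C\eps\}\setminus\R$ and locally bounded there, uniformly in $n$. By Vitali's theorem, $\langle\eta(s)f,f'\rangle$ continues holomorphically to this set.

Finally, \cite[\S5]{Ch} expresses $\eta_{x,y}(s)$ as a pairing of the resolvent with the fibers over $x$ and $y$. The wavefront set bounds for the resolvent show that this meromorphic function depends continuously on $(x,y)$ off the diagonal. A nonreal pole of $\eta_{x,y}$ with $\sigma>\frac12+C\eps$ would therefore be a pole of $\langle\eta(s)f,f'\rangle$, for suitable $f$ and $f'$ supported near $y$ and $x$. This is impossible, and Theorem \ref{thm:boundary} is proved. \qed

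\begin{thebibliography}{BMM16}

\bibitem[BMM16]{BMM} W. Ballmann, H. Matthiesen and S. Mondal, \emph{Small eigenvalues of closed surfaces}, J. Differential Geom. 103 (2016).

\bibitem[Bas92]{Ba} H. Bass, \emph{The Ihara--Selberg zeta function of a tree lattice}, Internat. J. Math. 3 (1992).

\bibitem[Cha22]{Ch} Y. Chaubet, \emph{Poincar\'e series for surfaces with boundary}, Nonlinearity 35 (2022).

\bibitem[DR24]{DR} N. V. Dang and G. Rivi\`ere, \emph{Poincar\'e series and linking of Legendrian knots}, Duke Math. J. 173 (2024).

\bibitem[Dol98]{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem[DFG15]{DFG} S. Dyatlov, F. Faure and C. Guillarmou, \emph{Power spectrum of the geodesic flow on hyperbolic manifolds}, Anal. PDE 8 (2015).

\bibitem[DZ16]{DZ16} S. Dyatlov and M. Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

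\bibitem[DZ17]{DZ17} S. Dyatlov and M. Zworski, \emph{Ruelle zeta function at zero for surfaces}, Invent. Math. 210 (2017).

\bibitem[FG18]{FG} F. Faure and C. Guillarmou, \emph{Horocyclic invariance of Ruelle resonant states for contact Anosov flows in dimension 3}, Math. Res. Lett. 25 (2018).

\bibitem[FT24]{FT} F. Faure and M. Tsujii, \emph{Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum}, Commun. Amer. Math. Soc. 4 (2024).

\bibitem[GLP13]{GLP} P. Giulietti, C. Liverani and M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013).

\bibitem[GHW18]{GHW} C. Guillarmou, J. Hilgert and T. Weich, \emph{Classical and quantum resonances for hyperbolic surfaces}, Math. Ann. 370 (2018).

\bibitem[GK80]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).

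\bibitem[HM23]{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023).

\bibitem[Hub59]{Hu} H. Huber, \emph{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen}, Math. Ann. 138 (1959).

\bibitem[Kat76]{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem[Kat82]{Ka} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[KS00]{KS} M. Kotani and T. Sunada, \emph{Zeta functions of finite graphs}, J. Math. Sci. Univ. Tokyo 7 (2000).

\bibitem[McK70]{Mc} H. P. McKean, \emph{An upper bound to the spectrum of $\Delta$ on a manifold of negative curvature}, J. Differential Geom. 4 (1970).

\bibitem[OR09]{OR} J.-P. Otal and E. Rosas, \emph{Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$}, Duke Math. J. 150 (2009).

\bibitem[Pat75]{Pa} S. J. Patterson, \emph{The Laplacian operator on a Riemann surface}, Compositio Math. 31 (1975).

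\bibitem[PS98]{PS} M. Pollicott and R. Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. 120 (1998).

\bibitem[RRW26]{RRW} F. Rodriguez Hertz, J. Rodriguez Hertz and W. Wu, \emph{Ergodicity of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.27697.

\bibitem[Sco78]{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978); correction, ibid. 32 (1985).

\bibitem[Sel56]{Se} A. Selberg, \emph{Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series}, J. Indian Math. Soc. 20 (1956).

\bibitem[Tsu10]{Ts} M. Tsujii, \emph{Quasi-compactness of transfer operators for contact Anosov flows}, Nonlinearity 23 (2010).

\end{thebibliography}

\end{document}
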